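\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\dist}{\operatorname{dist}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\title[Sharp regularity for principal-agent problems]{Sharp interior and boundary regularity for principal-agent problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
McCann, Rankin and Zhang proved interior $C^{1,1}$ regularity for principal-agent problems with non-negatively cross-curved benefit and uniformly $b^*$-convex cost. We show that under their hypotheses the solution is $C^{1,1}$ up to the boundary. For uniformly convex Lagrangians we relax the curvature assumption to the weak Ma--Trudinger--Wang condition, and prove this condition is necessary even for differentiability. Without $b^*$-convexity of the cost, the Hessian grows at most like the reciprocal of the distance to the boundary. This rate is attained: in every dimension $n\ge3$ we construct a smooth, uniformly convex domain on which the solution of the Rochet--Chon\'e problem is not $C^1$ up to the boundary.
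\end{abstract}
\maketitle

In a principal-agent problem a monopolist prices a range of products, knowing the distribution of her customers' tastes but not the taste of any one customer. The customers' indirect utility then minimizes an integral functional over a class of generalized convex functions \cite{Carlier,FKM,RC}. Its gradient determines who buys what, so regularity of the minimizer measures how much the purchases of nearby customers can differ. In this article we identify the curvature condition on preferences which governs this regularity, and the rate at which regularity can be lost at the boundary.

The model case, due to Rochet and Chon\'e \cite{RC}, is to minimize
\begin{equation}\label{eq:RC}
\Phi[u]:=\int_\X\Big[\frac12|Du-x|^2+u\Big]dx
\end{equation}
over nonnegative convex functions on a bounded convex domain $\X\subset\R^n$. The convexity constraint excludes most two-sided variations, so estimates have to come from comparison with a few well chosen competitors.

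For \eqref{eq:RC}, interior $C^1$ regularity is due to Rochet--Chon\'e and Carlier--Lachand-Robert \cite{CLR}, and interior $C^{1,1}$ regularity to Caffarelli and Lions \cite{CL}. For general preferences the corresponding results were obtained by Chen \cite{Chen} and by McCann, Rankin and Zhang \cite{MRZ}. Wang and Zhou \cite{WZ} gave interior $C^{1,\gamma}$ estimates for degenerate costs. These three papers assume the non-negative cross-curvature condition of Figalli, Kim and McCann \cite{FKM}, which makes the minimization a convex program.

Less is known at the boundary. Regularity in $C^1(\overline\X)$ for \eqref{eq:RC} was asserted in \cite{CLR}, but Chen, Figalli and Zhang \cite{CFZ} point out that the argument there is only interior. In the plane, their preprint obtains $C^1(\overline\X)$ regularity on convex domains and $C^{1,1}(\overline\X)$ regularity on strictly convex ones. Boundary regularity is also the standing assumption in the planar free boundary analysis of \cite{MRZ2}. We know of no earlier result deciding either property for $n\ge3$, and we show that both fail.

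Section \ref{sec:setting} states our three theorems. Section \ref{sec:simple} explains the mechanism for \eqref{eq:RC}, and Section \ref{sec:background} recalls background material. We prove the regularity estimate in Sections \ref{sec:main} and \ref{sec:key}, and the necessity of the curvature condition in Section \ref{sec:necessity}. Sections \ref{sec:example}--\ref{sec:profile} construct the boundary singularity.

\section{Setting and statement of results}\label{sec:setting}

\subsection{Economic model}

Customers $x\in\X$ have density $f$. Product $y\in\Y$ costs the monopolist $c(y)$ and is worth $b(x,y)$ to customer $x$. Faced with prices $v$, this customer obtains the utility $u(x)=\sup_y[b(x,y)-v(y)]$ by buying a maximizing product $Yu(x)$. A null product $y_\emptyset$ is always on offer at a fixed price. The monopolist chooses $v$ to maximize the integral of $(v-c)(Yu)f$.

\subsection{Mathematical formulation}

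We follow the notation of \cite{MRZ}. Let $\X,\Y\subset\R^n$ be bounded domains and let $b$ be smooth near $\overline\X\times\overline\Y$. We assume, for all $(x,y)\in\overline\X\times\overline\Y$:

\smallskip\noindent
\textbf{B1.} The maps $b_x(x,\cdot)$ on $\overline\Y$ and $b_y(\cdot,y)$ on $\overline\X$ are diffeomorphisms onto their images.\\
\textbf{B2.} The sets $b_x(x,\Y)$ and $b_y(\X,y)$ are convex.
\smallskip

Let $Y(x,\cdot)$ be the inverse of $b_x(x,\cdot)$. The weak Ma--Trudinger--Wang condition \cite{MTW,TW} is

\smallskip\noindent
\textbf{A3w.} $D_{p_kp_l}b_{x^ix^j}(x,Y(x,p))\,\xi^i\xi^j\eta_k\eta_l\ge0$ whenever $\xi\cdot\eta=0$.
\smallskip

\noindent Non-negative cross-curvature, called \textbf{B3}, is the same inequality for all $\xi,\eta$. Our hypothesis on the cost is uniform convexity of the Lagrangian
\[
G(x,p):=c(Y(x,p))-b(x,Y(x,p)).
\]
\textbf{C.} The cost $c$ is in $C^1(\overline\Y)$, and for some $\epsilon>0$ the function $G(x,p)-\epsilon|p|^2$ is convex in $p$ for every $x$.
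\smallskip

Functions $b(\cdot,y)+a$ with $y\in\overline\Y$ are called $b$-affine. A function $u$ on $\X$ is $b$-convex if at each point $x$ it is touched from below, globally, by a $b$-affine function. The set of the corresponding $y$ is $Yu(x)$. Such a $u$ is Lipschitz, and $Yu(x)=\{Y(x,Du(x))\}$ wherever it is differentiable. Exchanging $x$ and $y$ defines $b^*$-convexity. We call $c$ uniformly $b^*$-convex if moreover $D^2c(y)-b_{yy}(x,y)\ge\epsilon I$, where $x$ corresponds to the support at $y$.

\smallskip\noindent
\textbf{Principal-agent problem.} Given a $b$-affine function $\ell_\emptyset$, minimize
\[
L[u]:=\int_\X[G(x,Du)+u]f\,dx
\]
over $b$-convex functions $u\ge\ell_\emptyset$.
\smallskip

Solutions exist \cite{Carlier}. Without B3 they need not be unique, and our results apply to all of them. Boundary behaviour is controlled by
\[
N:=\sup_{y\in\overline\Y}\dist\big(Dc(y),b_y(\X,y)\big).
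\]
If $c$ is $b^*$-convex then $N=0$, since each $y\in\Y$ minimizes $c-b(x,\cdot)$ for some $x\in\overline\X$.

\begin{theorem}\label{thm:main}
Assume B1, B2, A3w and C. Let $f\ge\lambda>0$ have a concave modulus of continuity $\omega$ with $\omega(r)\ge r$. There is $C$, depending only on $b,c,\X,\Y,\lambda$ and $\sup f$, such that every solution $u$ is in $C^1(\X)$ and
\begin{equation}\label{eq:main}
|Yu(x_1)-Yu(x_0)|\le C\Big(\omega(r)+\frac{Nr}{d}\Big)
\end{equation}
whenever $|x_1-x_0|\le r\le d/C$, where $d=\dist(x_0,\partial\X)$. In particular:
\begin{enumerate}
\item If $f$ is Lipschitz, then $|D^2u(x)|\le C'(1+N/\dist(x,\partial\X))$ almost everywhere, with $C'$ depending also on the Lipschitz constant of $f$.
\item If $c$ is $b^*$-convex and $f\in C^{0,\gamma}(\X)$ with $0<\gamma\le1$, then $u\in C^{1,\gamma}(\overline\X)$.
\end{enumerate}
\end{theorem}

\begin{remark}
The main theorem of \cite{MRZ} assumes B1--B3, $c$ uniformly $b^*$-convex and $f\ge\lambda$ Lipschitz, and concludes $u\in C^{1,1}_{\rm loc}(\X)$. These hypotheses give the convexity in C \cite[Remark 4]{MRZ}, so (2) improves the conclusion to $C^{1,1}(\overline\X)$. (Differentiability of a $b^*$-convex $c$ is not needed: in Section \ref{sec:main} replace $Dc(y_*)$ by $b_y(x,y_*)$, where $x$ corresponds to a support of $c$ at $y_*$.) For \eqref{eq:RC}, $b^*$-convexity means $\Y\subset\overline\X$. This often fails, which is why we allow $N>0$.

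Condition A3w is strictly weaker than B3, as $b=x\cdot y+|x|^2|y|^2-2(x\cdot y)^2$ shows near the origin. The dependence on $\omega$ is optimal: if $\X=\Y=(0,1)$, $b=xy$, $c=y^2/2$, $\ell_\emptyset=0$ and $f$ is increasing, the solution is given by the classical formula $u'(x)=\big(x-f(x)^{-1}\int_x^1f\big)_+$.
\end{remark}

The next result is the analogue for this problem of Loeper's theorem in optimal transport \cite{Loeper}. It shows A3w cannot be weakened.

\begin{theorem}\label{thm:necessity}
Let $b$ be smooth near $(x_0,y_0)$ with $\det b_{xy}(x_0,y_0)\ne0$, and suppose A3w fails there. Then there are arbitrarily small balls $\X\ni x_0$ and $\Y\ni y_0$ satisfying B1 and B2, a smooth uniformly $b^*$-convex cost satisfying C, a $b$-affine $\ell_\emptyset$, and a positive $f\in C^\infty(\overline\X)$, such that no solution is differentiable throughout $\X$.
\end{theorem}

Our last result shows that the term $N/d$ is needed, already for \eqref{eq:RC}. The minimizer of \eqref{eq:RC} is unique, and by a bound of Chon\'e it is Lipschitz with constant $2\sup_\X|x|$ \cite[Lemma A.1]{MRZ2}. So Theorem \ref{thm:main} applies to it, with $\Y$ a large ball.

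\begin{theorem}\label{thm:example}
For each $n\ge3$ there is a bounded convex domain $\X\subset\R^n$, whose boundary is $C^\infty$ with positive principal curvatures, on which the minimizer $u$ of \eqref{eq:RC} is not in $C^1(\overline\X)$. More precisely, there are $x_*\in\partial\X$ and a one-parameter family of chords of $\X$ ending at $x_*$ such that $Du$ is constant on each chord, takes different values on different chords, and $|D^2u(x)|\ge1/(C|x-x_*|)$ along them. The set $\{u=0\}$ has positive volume.
\end{theorem}

We do not decide whether solutions are always $C^1(\overline\X)$ when $n=2$, $N>0$ and $b,c,f$ are general.

\section{The simplest case; the role of the boundary term}\label{sec:simple}

Let $u$ minimize \eqref{eq:RC}. Following Caffarelli and Lions, take an affine function $\ell$ with gradient $y$ and put $w=(\ell-u)_+$. Expanding $\Phi[u]\le\Phi[u+w]$ and integrating by parts gives
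\begin{equation}\label{eq:cacc}
\frac12\int_\X|Dw|^2\le(n+1)\int_\X w+\int_{\partial\X}w\,(y-x)\cdot\hat n.
\end{equation}
When $Du$ changes by $\varrho$ over a distance $r$, we will find $\ell$ for which $w$ has height of order $\varrho r$ and average slope at least of order $\varrho$. If $y\in\overline\X$ the last term in \eqref{eq:cacc} is nonpositive, and $\varrho\le Cr$ follows however close we are to the boundary. Otherwise that term costs a factor $N/d$. In Theorem \ref{thm:example} it exactly balances a singularity of this size.

\section{Background material: quasiconvexity}\label{sec:background}

By B1, B2 and compactness, the maps $b_x(x,\cdot)$ and $b_y(\cdot,y)$ are uniformly bi-Lipschitz. We use A3w only through the next two results.

\begin{theorem}[Loeper maximum principle {\cite[Theorem 3.2]{Loeper}}]\label{thm:loeper}
Assume B1, B2 and A3w. If $b_x(\bar x,y_*)$ lies on the segment from $b_x(\bar x,y_0)$ to $b_x(\bar x,y_1)$, then for all $x\in\overline\X$
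\[
b(x,y_*)-b(\bar x,y_*)\le\max_{i=0,1}\,[b(x,y_i)-b(\bar x,y_i)].
\]
\end{theorem}

The second is a form of the quantitative quasiconvexity of Guillen and Kitagawa \cite{GK}. A proof is included in Appendix \ref{sec:appendix}.

\begin{lemma}\label{lem:qq}
Assume B1, B2 and A3w. Let $u$ be $b$-convex and $\ell=b(\cdot,y)+a$. Let $(x_t)_{0\le t\le1}$ be a curve in $\X$ with $b_y(x_t,y)$ affine in $t$, and put $\psi(t)=(u-\ell)(x_t)$. Then $\psi\le\max\{\psi(0),\psi(1)\}$. Moreover, if $\psi(0)\le-h<0$ and $\psi(1)\le0$, then $\psi(1/2)\le-h/C$, where $C$ depends only on $b,\X,\Y$.
\end{lemma}

\section{Proof of Theorem \ref{thm:main} assuming a key lemma}\label{sec:main}

The following lemma plays the part of \cite[Lemma 9]{MRZ}. It does not use B3, and its constant does not depend on the distance to the boundary.

\begin{lemma}\label{lem:key}
Assume B1, B2 and A3w. There is $C=C(b,\X,\Y)$ with the following property. Let $u$ be $b$-convex, $|x_1-x_0|\le r\le\dist(x_0,\partial\X)/C$ with $r>0$, $y_i\in Yu(x_i)$, and $\varrho:=|y_1-y_0|>0$. Then there is $\ell_*=b(\cdot,y_*)+a$ such that $w=(\ell_*-u)_+$ and $S=\{w>0\}$ satisfy:
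\begin{enumerate}
\item $x_0\in S$, and $b_y(S,y_*)$ is convex;
\item $w\le C\varrho r$;
\item $\int_S|Dw|\ge\varrho|S|/C$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take any $y_i\in Yu(x_i)$ with $y_0\ne y_1$, and apply Lemma \ref{lem:key}. The function $u+w=\max\{u,\ell_*\}$ is admissible, so minimality and C give
\[
\epsilon\lambda\int_S|Dw|^2\,dx\le\int_S[G_p(x,D\ell_*)\cdot Dw+w]f\,dx.
\]
Pass to the coordinates $z=b_y(x,y_*)$, in which $\X$ and $S$ become convex sets $\tilde\X$ and $\tilde S$, and $x_0$ becomes $z_0$. By the chain rule,
\[
G_p(x,D\ell_*)\cdot D_xw=(z_*-z)\cdot D_zw,\qquad z_*:=Dc(y_*).
\]
Hence
\begin{equation}\label{eq:energy}
\frac1C\int_{\tilde S}|Dw|^2\le\int_{\tilde\X}F\,(z_*-z)\cdot Dw+\int_{\tilde S}Fw,
\end{equation}
where $F=f|\det\partial x/\partial z|$ has modulus of continuity $C\omega$.

Put $F_r(z)=\inf_{z'\in\tilde\X}[F(z')+C\omega(r)|z-z'|/r]$. Then $|DF_r|\le C\omega(r)/r$ and $0\le F_r\le F$, and concavity of $\omega$ gives $F-F_r\le C\omega(r)$. We replace $F$ by $F_r$ in the first term on the right of \eqref{eq:energy} and integrate by parts. Convexity of $\tilde\X$ gives $(z_*-z)\cdot\hat n\le N$ on $\partial\tilde\X$, so
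\[
\frac1C\int_{\tilde S}|Dw|^2\le\omega(r)\int_{\tilde S}|Dw|+\frac{\omega(r)}r\int_{\tilde S}w+N\int_{\partial\tilde\X}w.
\]
As in \cite{CLR,Chen}, the last integral is controlled using
\[
n|\tilde S|=\int_{\partial\tilde S}(z-z_0)\cdot\hat n\ge\frac dC\,\mathcal H^{n-1}(\partial\tilde S\cap\partial\tilde\X).
\]
Let $I$ be the mean of $|Dw|$ over $\tilde S$. Lemma \ref{lem:key} gives $\varrho\le CI$ and $w\le CIr$. By Jensen's inequality, $I^2\le CI(\omega(r)+Nr/d)$, which proves \eqref{eq:main}.

Taking $x_1=x_0$ and $r\to0$ shows $Yu$ is single-valued. It is continuous by \eqref{eq:main}, so $u\in C^1(\X)$ with $Du=b_x(x,Yu)$, and (1) follows.

For (2) we have $N=0$. Use coordinates $z=b_y(x,y_\emptyset)$, translated so that the convex set $\tilde\X$ contains $0$. Then $(1-s)\tilde\X$ has distance at least $s/C$ from $\partial\tilde\X$. Let $|z-z'|=r<1$. A bounded number of applications of \eqref{eq:main} shows that $Yu$ changes by at most $Cr^\gamma$ between $(1-r)z$ and $(1-r)z'$. Likewise it changes by at most $Cs^\gamma$ between $(1-s)z$ and $(1-s/2)z$, and the same holds for $z'$. Summing over $s=r,r/2,\dots$ gives (2).
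\end{proof}

\section{Proof of Lemma \ref{lem:key}: section width and gradient estimate}\label{sec:key}

\begin{proof}[Proof of Lemma \ref{lem:key}]
\textit{Step 1. (Choice of $\ell_*$)} Let $\ell_i=b(\cdot,y_i)+a_i$ support $u$ at $x_i$. The difference $\ell_1-\ell_0$ is nonpositive at $x_0$ and nonnegative at $x_1$, so it vanishes at some $\bar x$ on the segment $[x_0,x_1]$. Define $y_*$ by
\[
b_x(\bar x,y_*)=\tfrac12[b_x(\bar x,y_0)+b_x(\bar x,y_1)].
\]
Both $|y_*-y_i|$ are comparable to $\varrho$. So for any $\ell_*=b(\cdot,y_*)+a$,
\begin{equation}\label{eq:slopes}
\varrho/C_1\le|D(\ell_*-\ell_i)|\le C_1\varrho\quad\text{on }\X,\qquad i=0,1.
\end{equation}
Put $h=2C_1\varrho r$ and choose $a$ so that $\ell_*(\bar x)=\ell_0(\bar x)+h$. Then $w(x_0)\ge h/2$, and Theorem \ref{thm:loeper} gives
\begin{equation}\label{eq:height}
\ell_*-u\le\min_{i=0,1}(\ell_*-\ell_i)\le h\quad\text{on }\X.
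\end{equation}
This proves (2), and (1) follows from Lemma \ref{lem:qq}.

\textit{Step 2. (The section is thin)} Work in the coordinates $z=b_y(x,y_*)$, with the notation of Section \ref{sec:main}. Suppose $\tilde S$ contains a ball of radius $R$. At its centre $\ell_*-\ell_i\le h$ for some $i$, by \eqref{eq:height}. Follow the unit speed gradient descent of $\ell_*-\ell_i$ from the centre. It stays in the ball until time $R$, and there $\ell_*-\ell_i\ge w>0$. So \eqref{eq:slopes} gives $R\le Ch/\varrho\le Cr$.

Thus the convex set $\tilde S$ has inradius at most $Cr$. By John's lemma it has width less than $C_2r$ in the direction of some unit vector $e$.

\textit{Step 3. (Proof of (3))} Let $S'=z_0+\frac12(\tilde S-z_0)$. Lemma \ref{lem:qq} gives $w\ge h/C$ on $S'$. Since $\tilde\X$ is convex, $\dist(S',\partial\tilde\X)\ge\frac12\dist(z_0,\partial\tilde\X)$, and our restriction on $r$ makes this larger than $C_2r$. So for $z\in S'$ the segment from $z$ to $z+C_2re$ lies in $\tilde\X$ and ends outside $\tilde S$. Hence
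\[
\frac hC\le\int_0^{C_2r}|Dw(z+se)|\,ds.
\]
Integrating over $S'$ gives $2^{-n}|\tilde S|h/C\le C_2r\int_{\tilde S}|Dw|$, which is (3).
\end{proof}

\section{Proof of Theorem \ref{thm:necessity}: necessity of A3w}\label{sec:necessity}

We concentrate the customers near two points at which the monopolist can extract the whole surplus. This pins $u$ to a kink which no $b$-convex function can round off. The last step is Loeper's argument from \cite{Loeper}.

\begin{proof}[Proof of Theorem \ref{thm:necessity}]
\textit{Step 1. (Setup)} Let $\X=B_R(x_0)$, $\Y=B_{\kappa R}(y_0)$ and
\[
c(y)=b(x_0,y)+\tfrac12|y-y_0|^2.
\]
For a small fixed $\kappa$ and all small $R$, conditions B1 and B2 hold and $Dc(y)\in b_y(\X,y)$ on $\overline\Y$. Each $c-b(x,\cdot)$ has Hessian $I+O(R)$, so it is minimized at any critical point, and $c$ is uniformly $b^*$-convex. At $p_0=b_x(x_0,y_0)$ we have $G_{pp}(x_0,p_0)=Y_p^TY_p>0$, so C holds for small $R$.

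Let $\xi\perp\eta$ violate A3w, and put
\[
y_s=Y(x_0,p_0+s\eta),\qquad\ell_s=b(\cdot,y_s)-b(x_0,y_s).
\]
After shrinking $\eta$, the function $s\mapsto b_{xx}(x_0,y_s)\xi\cdot\xi$ is strictly concave on $[0,1]$. Thus $\ell_{1/2}-\frac12(\ell_0+\ell_1)$ vanishes with its gradient at $x_0$, and has positive second derivative there in the direction $\xi$. This direction is tangent to the hypersurface $\{\ell_0=\ell_1\}$, so there is $x_1\in\X$ with
\begin{equation}\label{eq:violation}
\ell_{1/2}(x_1)>\ell_0(x_1)=\ell_1(x_1).
\end{equation}
We take $\ell_\emptyset=\ell_1$.

\textit{Step 2. (Full extraction)} Minimizing $L$ is the same as minimizing $\int e_uf$, where
\[
e_u(x):=\Big[G(x,Du)-\min_{\overline\Y}\,(c-b(x,\cdot))\Big]+[u(x)-\ell_1(x)]
\]
is a sum of two nonnegative terms. The unique minimizer of $c-b(x_0,\cdot)$ is $y_0$. Let $\hat y$ be the minimizer of $c-b(x_1,\cdot)$. It differs from $y_0$ by B1. Put $\hat\ell=b(\cdot,\hat y)-b(x_1,\hat y)+\ell_1(x_1)$. Adding the two minimality inequalities gives
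\[
b(x_0,\hat y)-b(x_1,\hat y)<b(x_0,y_0)-b(x_1,y_0)=-\ell_1(x_1),
\]
so $\hat\ell(x_0)<0$. For small $\tau>0$ the admissible function $\max\{\ell_1,\ell_0+\tau,\hat\ell+2\tau\}$ therefore equals $\ell_0+\tau$ near $x_0$ and $\hat\ell+2\tau$ near $x_1$. Its $e_u$ is bounded, is continuous near these two points, and equals $\tau$ and $2\tau$ at them.

Let $f_k$ be $1/k$ plus mollifications at scale $1/k$ of the unit masses at $x_0$ and $x_1$. Let $u_k$ be any solution for $f_k$. Since $\tau$ was arbitrary, $\int e_{u_k}f_k\to0$. So $e_{u_k}\to0$ along a sequence of points tending to $x_0$, and along one tending to $x_1$. Along the first, $Yu_k\to y_0$. Every uniform subsequential limit $u_\infty$ of the equi-Lipschitz functions $u_k$ thus satisfies
\[
u_\infty\ge\max\{\ell_0,\ell_1\},\qquad u_\infty(x_0)=0,\qquad u_\infty(x_1)=\ell_1(x_1).
\]

\textit{Step 3. (The kink)} Suppose infinitely many $u_k$ are differentiable throughout $\X$, and take such a limit along them. For some $K>0$,
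\[
u_\infty-\ell_{1/2}\ge\tfrac12(\ell_0+\ell_1)-\ell_{1/2}\ge-K|x-x_0|^2.
\]
So $u_k-\ell_{1/2}+2K|x-x_0|^2$ attains its minimum at points $\bar x_k\to x_0$. Then $Du_k(\bar x_k)\to D\ell_{1/2}(x_0)$, and hence $Yu_k(\bar x_k)\to y_{1/2}$. The supports of $u_k$ at $\bar x_k$ converge to $\ell_{1/2}$, so $u_\infty\ge\ell_{1/2}$. At $x_1$ this contradicts \eqref{eq:violation}. Therefore $f=f_k$ has the required property for large $k$.
\end{proof}

\section{Proof of Theorem \ref{thm:example} assuming two lemmas}\label{sec:example}

From now on $n\ge3$ and $\alpha=(n-2)/2$. We may replace the constraint $u\ge0$ in \eqref{eq:RC} by $u\ge\ell_\emptyset$ for any affine $\ell_\emptyset$. Indeed, subtracting $\ell_\emptyset$ from $u$ and translating $\X$ by $-D\ell_\emptyset$ restores the original problem.

Our domain is a large ball modified in a small cap. In the cap, $u$ is affine on each member of a family of hyperplane sections. These begin parallel and end by pivoting about a single boundary point. We verify optimality section by section, in the spirit of the sweeping conditions of Rochet and Chon\'e \cite{RC}. The first lemma deals with the rest of the ball, where $u$ is not explicit.

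\begin{lemma}\label{lem:top}
Write $x=(x',t)\in\R^{n-1}\times\R$ and put
\[
\B^+=\{t>0,\ |x'|^2<1+Rt-t^2\},\qquad\Sigma=\{t=0,\ |x'|<1\},\qquad T_0=\frac{|\B^+|}{|\Sigma|}.
\]
For arbitrarily large $R$ there is a Lipschitz convex function $u^+\ge-T_0t$ on $\B^+$, vanishing on $\Sigma$, such that
\[
E^+(\phi):=\int_{\B^+}[(Du^+-x)\cdot D\phi+\phi]-T_0\int_\Sigma\phi
\]
is nonnegative for every Lipschitz convex $\phi$, and $E^+(u^+)=0$.
\end{lemma}

The second lemma supplies the slope of the boundary in the cap. Fix $\vartheta$ with $\frac{n-2}{n-1}<\vartheta<\frac{6(n-2)}{6n-7}$. Let $\nu$ be a probability measure with positive density on $(-1,1)$, let $\rho>0$ be continuous and integrable, and put $\bar\rho=\int\rho\,d\nu$. We call $\rho$ \emph{balanced} for $\nu$ if
\begin{enumerate}
\item[P1.] $\int\xi(\rho-\bar\rho)\,d\nu=0$;
\item[P2.] $\inf\rho>\vartheta\bar\rho$;
\item[P3.] $\liminf_{|\xi|\to1}\rho>\bar\rho$;
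\item[P4.] $\int(\xi-a)_+(\rho-\bar\rho)\,d\nu>0$ for $|a|<1$.
\end{enumerate}
By P1 and P4, $\int\psi\,(\rho-\bar\rho)\,d\nu\ge0$ for every Lipschitz convex $\psi$. Let $\nu_0$ be the probability measure proportional to $(1-\xi^2)^\alpha d\xi$.

For $j=1,2,3$ fix a smooth nonincreasing $\zeta_j$, equal to $1$ on $(-\infty,-j-1]$ and to $0$ on $[-j,\infty)$. Put
\[
\theta=\zeta_3,\qquad\kappa(s)=\int_0^s\theta,\qquad\tau(\xi,s)=s+\kappa(s)\xi,\qquad J=\partial_s\tau=1+\theta(s)\xi.
\]
The lines $\xi\mapsto\tau(\xi,s)$ are horizontal for $s\ge-3$. For $s\le-4$ they pass through a common point with $\xi=-1$.

\begin{lemma}\label{lem:profile}
There are $\epsilon_1>0$ and a smooth function $\Gamma(\xi,\tau)\ge1$ on $\R^2$ such that:
\begin{enumerate}
\item $\Gamma=1$ for $\tau\ge0$, $\Gamma_\tau<0$ for $\tau<0$, and $\Gamma_\xi=0$ for $\tau\ge-1$;
\item $\Gamma=\Gamma(0,\tau)-\zeta_1(\tau)\xi^2$ for $\tau\ge-2$ and $|\xi|\le2$;
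\item $\rho_s(\xi):=\Gamma(\xi,\tau(\xi,s))J/(1-\xi^2)$ satisfies $\int\xi\rho_s\,d\nu_0=0$ for all $s$;
\item if $-6\le s\le-2$, if $\rho/\rho_s$ and $d\nu/d\nu_0$ are uniformly within $\epsilon_1$ of $1$, and if $\rho,\nu$ satisfy P1, then $\rho$ is balanced for $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:example}]
Write $x=(\xi,t,z)\in\R\times\R\times\R^{n-2}$, so that $x'=(\xi,z)$. We first fix $\Gamma$. We then take $R$ from Lemma \ref{lem:top} with $RT_0$ large, and finally take $\delta>0$ small. Constants in $O(\delta)$ may depend on $R$.

\textit{Step 1. (The lines)} Put
\[
\tilde W(\xi,t)=1-\xi^2-t^2+R\int_0^t\Gamma(\xi,t'/\delta)\,dt',\qquad|\xi|\le R+2.
\]
For $t>0$ the inequality $|z|^2<\tilde W$ describes $\B^+$. The function $\beta_0(s)=s-\kappa(s)$ equals a constant $\beta_*$ for $s\le-4$. Let $t_*=\delta\beta_*$, and let $\xi_*$ be the zero of $\tilde W(\cdot,t_*)$ near $-1$. For $-6\le s\le0$ consider the line
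\[
t=\beta(s)+k(s)\xi:=\delta[\beta_0(s)+\kappa(s)(\xi-\xi_*)].
\]
Its $s$-derivative is $\delta J_\delta$, where $J_\delta=1-\theta+\theta(\xi-\xi_*)$.

Along this line $\tilde W$ is $O(\delta)$-close in $C^2$ to $1-\xi^2$. So it is positive exactly on a segment $I_s$, given by $\xi_-(s)<\xi<\xi_+(s)$. For $s\le-4$ the left endpoint of $I_s$ is $(\xi_*,t_*)$. Let $\hat\xi\in(-1,1)$ be the increasing affine parameter on $I_s$. Then, uniformly on $I_s$,
\begin{equation}\label{eq:compare}
\tilde W=(1-\hat\xi^2)(1+O(\delta)),\qquad J_\delta=(1+\theta\hat\xi)(1+O(\delta)).
\end{equation}
The second formula compares affine functions, so it suffices to check it at the endpoints. It is clear at the right one. At the left one it follows from $|\xi_--\xi_*|\le C\delta(\beta_0-\beta_*)\le C\delta(1-\theta)$, where we used that $1-\theta=\beta_0'$ is nondecreasing.

In particular $J_\delta>0$ on $I_s$. Also $\tilde W_t>0$ where $t\le0$ and $t=O(\delta)$. So for fixed $\xi$ the set of $s$ with $\xi_-(s)<\xi<\xi_+(s)$ is an interval, on which $t$ strictly increases up to $0$. It follows that the segments $I_s$, $-5<s<0$, foliate the region $\{\tilde W>0,\ t<0,\ h<0\}$, where
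\[
h:=\beta(-5)+k(-5)\xi-t.
\]

\textit{Step 2. (The products and a correction)} Let
\[
A(s)=\int_{I_s}\tilde W^\alpha d\xi,\qquad\tilde M(s)=\int_{I_s}\xi\tilde W^\alpha d\xi.
\]
Using the parameter $\hat\xi$ one sees these are smooth in $(s,\delta)$ up to $\delta=0$. At $\delta=0$, $A$ is constant, $\tilde M=0$, and
\[
\partial_\delta\tilde M=\alpha R\int_{-1}^1\xi(1-\xi^2)^{\alpha-1}\int_0^{\tau(\xi,s)}\Gamma(\xi,\tau')\,d\tau'd\xi.
\]
This vanishes at $s=0$, and its $s$-derivative vanishes by Lemma \ref{lem:profile}(3). Hence $\tilde M=O(\delta^2)$ in $C^2[-6,0]$.

Solve for $T,M,y^1$ and $m$ the system
\begin{equation}\label{eq:ode}
\begin{aligned}
(TA)'&=-(\beta'A+k'M),&(TM)'&=y^1(TA)',\\
(y^1)'&=-km,&(1+k^2)m&=\beta'+k'y^1-T',
\end{aligned}
\end{equation}
with $(T,M,y^1)=(T_0,0,0)$ at $s=0$. For $\delta=0$ the solution is constant. So for small $\delta$ it exists on $[-6,0]$ and is smooth in $(s,\delta)$. In $C^2$ we get $T-T_0,m=O(\delta)$, then $y^1=O(\delta^2)$, and then $M=O(\delta^3)$. Put $y^2=\beta+ky^1-T$, so that $(y^2)'=m$.

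Fix a smooth odd $\chi$ supported in $(-\frac12,\frac12)$ with $\int\xi\chi=1$. Define $W$ by
\[
W^\alpha=\tilde W^\alpha+(M-\tilde M)(s)\chi(\xi)\quad\text{on }I_s,
\]
and $W=\tilde W$ elsewhere. Then
\begin{equation}\label{eq:AM}
\int_{I_s}W^\alpha d\xi=A,\qquad\int_{I_s}\xi W^\alpha d\xi=M.
\end{equation}
For $s\ge-2$ we have $k=y^1=M=\tilde M=0$, so $W=\tilde W$ for $t\ge-2\delta$. On the convex set $\mathcal D=\{|\xi|\le R+2,\ h\le\delta/4\}$ the difference $W-\tilde W$ is smooth, and is $O(\delta^2)$ in $C^2$ as a function of $(\xi,t/\delta)$.

\textit{Step 3. (The domain and the candidate)} For $t\ge-\delta$ the Hessian of $W$ is diagonal with entries at most $-2$. On $\mathcal D\cap\{t\le-\delta\}$,
\[
W_{\xi\xi}=-2+O(\delta),\qquad W_{\xi t}=O(1),\qquad W_{tt}\le-1/(C\delta).
\]
So $W$ is uniformly concave on $\mathcal D$. Take a smooth convex $H$ vanishing on $(-\infty,0]$ with $H(\delta/4)>\sup W$, and set
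\[
Q=|z|^2-W+H(h),\qquad\X=\{(\xi,t)\in\mathcal D,\ Q<0\}.
\]
The function $Q$ is smooth, uniformly convex, and positive over $\partial\mathcal D$. So $\X$ is bounded and convex, and its boundary is smooth with positive principal curvatures. The line $h=0$ meets $\{W>0\}$ only in $I_{-5}$, so $h<0$ on the connected set $\B^+$, and $\X\cap\{t>0\}=\B^+$. The part of $\X$ in $\{t\le0\}$ consists of the cap $\X_0=\X\cap\{h\ge0\}$ and the \emph{leaves} $\{(\xi,t)\in I_s,\ |z|^2<W\}$, $-5<s\le0$.

Put $\ell_s=y^1(s)\xi+y^2(s)t-\int_0^sm\beta$ and $\ell_\emptyset=\ell_{-5}$. Thus $\ell_0=-T_0t$ and $\partial_s\ell_s=m(t-\beta-k\xi)$. Define
\[
u=u^+\text{ on }\B^+,\qquad u=\ell_s\text{ on the leaf }s,\qquad u=\ell_\emptyset\text{ on }\X_0.
\]
On the leaves,
\[
Du=(y^1,y^2,0),\qquad\Delta u=\mu(s)/J_\delta,\qquad\mu:=(1+k^2)m/\delta.
\]
Step 4 shows $m>0$. Granting this, $u=\max_{-5\le s\le0}\ell_s$ on $\X\cap\{t\le0\}$. On each side of $\Sigma$ the function $u-\ell_0$ is convex and nonnegative, and it vanishes on $\Sigma$. So $u$ is convex, and $u\ge\ell_\emptyset$.

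\textit{Step 4. (Estimates on the leaves)} Put
\[
\Theta=(x-Du)\cdot D\log W,\qquad\sigma=W^\alpha(3-\Delta u+\alpha\Theta).
\]
We claim that for $-5<s<0$ and every Lipschitz convex $\psi(\xi)$,
\begin{equation}\label{eq:leaf}
n+1\le\Delta u\le2+\frac{n-1}2\Theta\quad\text{on }I_s,\qquad\int_{I_s}\psi\,\sigma J_\delta\,d\xi\ge0.
\end{equation}

In the $(\xi,t)$ plane, $\sigma=W^\alpha-\operatorname{div}(W^\alpha(Du-x))$, and $(x-Du)\cdot(-k,1)=T$ on $I_s$. Multiply $\sigma$ by $1$ or by $\xi$, and integrate by parts between $I_s$ and $I_0$. The lateral boundary contributes nothing because $W=0$ there. Differentiating in $s$ and using \eqref{eq:AM} and \eqref{eq:ode}, we find
\begin{equation}\label{eq:moments}
\begin{aligned}
\delta\int_{I_s}\sigma J_\delta\,d\xi&=(TA)'+\beta'A+k'M=0,\\
\delta\int_{I_s}\xi\sigma J_\delta\,d\xi&=(TM)'+y^1(\beta'A+k'M)=0.
\end{aligned}
\end{equation}

Suppose first $s\ge-2$. The segments are horizontal, and by Lemma \ref{lem:profile}(2), $W=g(t)-j(t)\xi^2$ with $j'\ge0$. Here $g,j=1+O(\delta)$ and
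\[
K:=T\Big(\frac{g'}g-\frac{j'}j\Big)=RT_0\Gamma(1,t/\delta)+O(\delta)>2.
\]
Since $A$ is proportional to $g^{(n-1)/2}j^{-1/2}$, equation \eqref{eq:ode} and a direct computation give
\[
\Delta u=2+\frac T2\Big((n-1)\frac{g'}g-\frac{j'}j\Big),\qquad\Theta=T\frac{g'}g+(K-2)\frac{j\xi^2}W.
\]
These formulas imply both bounds on $\Delta u$. They also show $\sigma/W^\alpha$ is even and increasing in $|\xi|$. So $\sigma$ has signs $+,-,+$ along $I_s$. Subtract from $\psi$ the affine function which agrees with it at the two sign changes. The difference has the same signs as $\sigma$, so \eqref{eq:moments} gives the last inequality in \eqref{eq:leaf}.

Now suppose $s\le-2$. We have
\begin{equation}\label{eq:Theta}
(x-Du)\cdot DW=RT_0\Gamma(\xi,t/\delta)-2\xi^2+O(\delta),
\end{equation}
so $\Theta\ge RT_0/2$. Let $\nu$ be the probability measure proportional to $W^\alpha d\hat\xi$, and let $\rho=(3+\alpha\Theta)J_\delta/(\alpha RT_0)$. By \eqref{eq:compare} and \eqref{eq:Theta},
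\[
\Big|\frac\rho{\rho_s(\hat\xi)}-1\Big|\le\frac{C(n)}{RT_0}+O(\delta),\qquad\frac{d\nu}{d\nu_0}=1+O(\delta).
\]
Since $\sigma J_\delta=W^\alpha(\alpha RT_0\rho-\mu)$, the identities \eqref{eq:moments} say that $\mu=\alpha RT_0\bar\rho$ and that P1 holds. By Lemma \ref{lem:profile}(4), $\rho$ is balanced for $\nu$. This gives the last inequality in \eqref{eq:leaf}. As $\bar\rho\ge1/2$ and $J_\delta\le3$, we have $\Delta u\ge\alpha RT_0/6$. By P2, $\vartheta\Delta u\le3+\alpha\Theta$. Since $\alpha/\vartheta<(n-1)/2$, both bounds on $\Delta u$ follow for large $RT_0$.

\textit{Step 5. (Optimality)} The minimizer is Lipschitz, so it suffices to compare $u$ with Lipschitz convex functions $\bar u\ge\ell_\emptyset$. Put $\phi=\bar u-u$. On $\X\cap\{t<0\}$ the gradient $Du$ is bounded and locally Lipschitz, and $D^2u$ is integrable. Convexity of $\Phi$ and integration by parts give
\[
\Phi[\bar u]-\Phi[u]\ge E^+(\phi)+\int_{\X\cap\{t<0\}}(n+1-\Delta u)\phi+\int_{\partial\X\cap\{t<0\}}(Du-x)\cdot\hat n\,\phi.
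\]
By Lemma \ref{lem:top}, $E^+(\phi)=E^+(\bar u)\ge0$.

On $\X_0$ we have $\phi\ge0$ and $\Delta u=0$. Also $|\xi|,|z|\le1+O(\delta)$, formula \eqref{eq:Theta} still holds, and
\[
(Du-x)\cdot DQ=(x-Du)\cdot DW-2|z|^2+H'(h)(T(-5)-h)>0.
\]
So $\X_0$ contributes a nonnegative amount.

On the union of the leaves, integrate first in $z$. Let $\phi_c$ be the value of $\phi(\xi,t,\cdot)$ at $0$, let $\phi_i$ be its mean over the ball $|z|^2<W$, and let $\phi_b$ be its mean over the sphere $|z|^2=W$. On the boundary, $(Du-x)\cdot DQ=W(\Theta-2)$. So the contribution of the leaves, divided by the volume of the unit ball of $\R^{n-2}$, is
\begin{equation}\label{eq:fibre}
\iint W^\alpha\big[\alpha(\Theta-2)\phi_b-(\Delta u-n-1)\phi_i\big]\,d\xi\,dt.
\end{equation}
The function $\phi$ is convex on each leaf, so
\[
\phi_c\le\phi_b,\qquad\phi_i\le\frac1{n-1}\phi_c+\frac{n-2}{n-1}\phi_b.
\]
The two bounds on $\Delta u$ in \eqref{eq:leaf} say precisely that
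\[
\alpha(\Theta-2)\ge\frac{n-2}{n-1}(\Delta u-n-1)\ge0.
\]
Therefore \eqref{eq:fibre} is at least
\[
\iint\sigma\phi_c\,d\xi\,dt=\delta\int_{-5}^0\int_{I_s}\phi_c\,\sigma J_\delta\,d\xi\,ds.
\]
This is nonnegative by \eqref{eq:leaf}, because $\phi_c$ is convex on each $I_s$. Hence $u$ is the minimizer.

Finally, the chords $I_s\times\{0\}$ with $-5<s<-4$ all end at $x_*=(\xi_*,t_*,0)\in\partial\X$. On them $Du=(y^1(s),y^2(s),0)$ with $y^2$ strictly increasing, and $\Delta u=\mu(s)/(\xi-\xi_*)$ with $\mu$ bounded below. Since $u=\ell_\emptyset$ on $\X_0$, the translation described at the start of this section completes the proof.
\end{proof}

\section{Proof of Lemma \ref{lem:top}: bunching in a ball}\label{sec:top}

We solve the problem on the unit ball $B$ with a distant null product, and show that near the bottom of $B$ the solution depends on $t$ alone. Bunching of this kind on squares is studied in \cite{RC,MRZ2}, and the limit of a distant null product in \cite{OB}.

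\begin{proof}[Proof of Lemma \ref{lem:top}]
Let $\Sigma_t$ be the slice of $B$ at height $t$, with radius $r(t)=\sqrt{1-t^2}$ and area $A(t)$. Let $V(t)$ be the volume of $B$ above it, and put $T=V/A$. Fix $t_1\in(-1,0)$ so close to $-1$ that $Tr'>r$ on $(-1,t_1]$.

For large $a$, let $u$ minimize $\Phi$ on $B$ subject to $u\ge\ell_\emptyset:=-a(t+1)$. It is Lipschitz, and $C^{1,1}_{\rm loc}$ by Theorem \ref{thm:main}. By uniqueness it is invariant under orthogonal maps of $x'$. So $u\ge g(t):=u(0,t)$.

\textit{Step 1. (A point where $g''$ is large)} We first show $\inf g'\le-a$, by Armstrong's exclusion argument \cite{Armstrong}. Otherwise $u-\ell_\emptyset\ge\eta(t+1)$ for some $\eta>0$, so $\{u-\ell_\emptyset<\epsilon\}$ has volume $O(\epsilon^{(n+1)/2})=o(\epsilon)$. Replacing $u$ by $\max\{u-\epsilon,\ell_\emptyset\}$ would then lower $\Phi$ by at least $\epsilon|B|-o(\epsilon)$.

Next, $\Phi[u]\le\Phi[0]$ and $u\ge-2a$ give $\int|Du|^2\le Ca$. By convexity, $|g'(t_1)|\le C\sqrt a$, with $C$ independent of $a$. Since $g'$ is locally Lipschitz, for large $a$ there is $\bar t\in(-1,t_1)$ with
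\[
y:=g'(\bar t)>-a,\qquad g''(\bar t)>2(n+1)^2.
\]

\textit{Step 2. (The function $u$ is constant on $\Sigma_{\bar t}$)} Let $\ell=g(\bar t)+y(t-\bar t)$ be the support at $(0,\bar t)$, and put $w=(\ell+h-u)_+$. As $h\to0$, the set $S=\{w>0\}$ lies in a slab about $\Sigma_{\bar t}$ whose width $D$ satisfies $D^2=(8+o(1))h/g''(\bar t)$. The function $w$ is concave on $S$ with maximum $h$, so $\int w\ge h|S|/(n+1)$. If $w$ vanished on $\partial B$, the Cauchy--Schwarz inequality, Poincar\'e's inequality and \eqref{eq:cacc} would give
\[
\frac h{n+1}\int w\le\int w^2\le\frac{D^2}{\pi^2}\int|Dw|^2\le\frac{2(n+1)D^2}{\pi^2}\int w.
\]
For small $h$ this contradicts the choice of $\bar t$. Letting $h\to0$, we find $u=\ell$ at a point of the rim of $\Sigma_{\bar t}$. By symmetry and convexity, $u=\ell$ on $\Sigma_{\bar t}$.

\textit{Step 3. (The solution below $\Sigma_{\bar t}$)} Define $U$ on $[-1,t_1]$ by $U(-1)=0$ and $U'=\max\{t-T,-a\}$. Since $(t-T)'=2+(n-1)Tr'/r$, the function $U$ is convex. It equals $\ell_\emptyset$ near $t=-1$. For $t_0\le t_1$ put
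\[
E^-_{t_0}(\phi)=\int_{B\cap\{t<t_0\}}[(DU-x)\cdot D\phi+\phi]+T(t_0)\int_{\Sigma_{t_0}}\phi.
\]
Let $\phi_i(t)$ and $\phi_b(t)$ be the means of $\phi$ over $\Sigma_t$ and over its rim. Integration by parts gives
\begin{align*}
E^-_{t_0}(\phi)={}&\int_{-1}^{t_0}A\Big[(n+1-U'')\phi_i+(n-1)\Big((t-U')\frac{r'}r-1\Big)\phi_b\Big]dt\\
&+\big[A\,(U'-t+T)\,\phi_i\big]_{t=t_0}.
\end{align*}
Where $U'=t-T$, the two coefficients in the integral are opposite and that of $\phi_b$ is positive. Where $U'=-a$, both are positive for large $a$. The coefficient in the last term is nonnegative, and vanishes unless $U=\ell_\emptyset$ up to $t_0$. Hence $E^-_{t_0}(\phi)\ge0$ if $\phi$ is convex on each slice and nonnegative where $U=\ell_\emptyset$. Equality holds if $\phi$ depends only on $t$ and vanishes where $U=\ell_\emptyset$.

Let $\tilde U(-1)=0$ and $\tilde U'=\min\{U',y\}$. Define $\tilde u=\tilde U$ for $t\le\bar t$ and $\tilde u=u-g(\bar t)+\tilde U(\bar t)$ for $t\ge\bar t$. By Step 2, $\tilde u$ is admissible, and $u_t\le y$ below $\Sigma_{\bar t}$. With $\phi=u-\tilde U$,
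\[
\Phi[u]-\Phi[\tilde u]\ge E^-_{\bar t}(\phi)+\int_{B\cap\{t<\bar t\}}(\tilde U'-U')(u_t-\tilde U')\ge0.
\]
So $u=\tilde u$ by uniqueness, and $\tilde U'(\bar t)=y>-a$. Choose $t_0<\bar t$ with $-a<t_0-T(t_0)<y$. Then $u=U$ up to a height slightly above $t_0$, and $U''>0$ near $t_0$.

\textit{Step 4. (Localization)} Let $E(\phi)=\int_B[(Du-x)\cdot D\phi+\phi]$, and put $E^+=E-E^-_{t_0}$. This functional involves only the values of $\phi$ on $\{t\ge t_0\}$, and $E^+(1)=0$. By minimality, $E(\phi)\ge0$ whenever $u+\epsilon\phi$ is admissible for some $\epsilon>0$.

Let $\psi(t)$ vanish near $-1$, with $\psi''$ a smooth bump of unit mass supported just below $t_0$. Both signs of $\psi$ and both signs of $u-\ell_\emptyset$ are admissible variations, and $E^-_{t_0}$ vanishes on these functions by Step 3. Hence $E^+(\psi)=E^+(u-\ell_\emptyset)=0$. It follows that $E^+(t)=E^+(u)=0$.

Now let $\phi$ be Lipschitz and convex on $B\cap\{t>t_0\}$. Extend it to a Lipschitz convex function on $B$, and add a constant to make it positive. For $K>0$ the function $\phi_K=(\phi+K(t-t_0))_+$ is convex and nonnegative, so
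\[
E^+(\phi)=E^+(\phi_K)\ge-E^-_{t_0}(\phi_K).
\]
Below $\Sigma_{t_0}$, the function $\phi_K$ is uniformly bounded and supported in a slab of thickness $O(1/K)$. By the formula in Step 3, the right side tends to zero as $K\to\infty$. Thus $E^+(\phi)\ge0$.

Finally, use the coordinates $(x',t-t_0)/r(t_0)$ and put
\[
u^+=r(t_0)^{-2}[u-U(t_0)-t_0(t-t_0)].
\]
This gives the lemma with $R=2|t_0|/r(t_0)$, which tends to infinity as $t_1\to-1$.
\end{proof}

\section{Proof of Lemma \ref{lem:profile}: the boundary profile}\label{sec:profile}

\begin{proof}[Proof of Lemma \ref{lem:profile}]
\textit{Step 1. (Stability)} The functions balanced for $\nu_0$ form a convex cone. Let $\mathcal K$ be the convex hull of finitely many of them. We claim there is $\epsilon_0>0$ such that, if $\rho\in\mathcal K$ and
\begin{equation}\label{eq:stable}
\tilde\rho\ge(1-\epsilon_0)\rho,\qquad\int|\tilde\rho-\rho|\,d\nu_0\le\epsilon_0,\qquad\Big|\frac{d\nu}{d\nu_0}-1\Big|\le\epsilon_0,
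\end{equation}
then $\tilde\rho$ is balanced for $\nu$ as soon as P1 holds.

Indeed, P2 and P3 hold on $\mathcal K$ with a uniform margin, the latter on fixed neighbourhoods of $\pm1$, so they persist. By P1 we may replace $(\xi-a)_+$ by $(a-\xi)_+$ in P4, so P4 holds for $a$ in those neighbourhoods. For the remaining compact set of $a$, P4 holds on $\mathcal K$ with a uniform margin, and so also persists.

We also note that P4 follows from P1 when $\rho-\bar\rho$ has signs $+,-,+$. To see this, subtract from $(\xi-a)_+$ its affine interpolant at the sign changes.

\textit{Step 2. (Three profiles)} Take a smooth $q_1\ge1$ on $\R$ equal to $6-\xi^2$ for $|\xi|\le2$. Since $\int(1-\xi^2)^{-1}d\nu_0=\frac{n-1}{n-2}$, the function
\[
\rho^1:=\frac{q_1}{1-\xi^2}=1+\frac5{1-\xi^2}
\]
has infimum $6$ and mean $\frac{6n-7}{n-2}$. It is even and increasing in $|\xi|$, so it is balanced for $\nu_0$.

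Let $P$ be the monic quadratic orthogonal to affine functions with respect to $d\nu_0/(1-\xi)$. It has two simple zeros in $(-1,1)$. For small $\eta_0>0$ the polynomial $1-\xi+\eta_0P$ is positive on $[-1,1]$, and $1+\eta_0P/(1-\xi)$ is balanced for $\nu_0$, with mean $1$. Take a smooth $q_3>q_1$ on $\R$ which on $[-1,1]$ is a large multiple of this polynomial. Then $\rho^3:=q_3/(1-\xi)$ is balanced.

Fix a nonzero smooth $\chi_0\ge0$ supported in $(\frac14,\frac12)$. Let $0\le\zeta\le1$ be smooth, equal to $1$ for $\xi\le-1+\epsilon$ and to $0$ for $\xi\ge-1+2\epsilon$. Put
\[
q_2=q_1+\zeta(q_3-q_1)+a_0\chi_0,\qquad\rho^2=\frac{q_2}{1-\xi^2},
\]
where $a_0>0$ is chosen so that $\int\xi\rho^2d\nu_0=0$. Since $\alpha>0$, both $a_0$ and $\int(\rho^2-\rho^1)\,d\nu_0$ tend to zero with $\epsilon$. For small $\epsilon$, Step 1 shows $\rho^2$ is balanced. Moreover $1\le q_1\le q_2\le q_3$, and $q_2=q_3$ for $\xi\le-1+\epsilon$.

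\textit{Step 3. (Interpolation)} For $\xi>-1$ the map $s\mapsto\tau(\xi,s)$ is an increasing diffeomorphism of $\R$, equal to the identity for $s\ge-3$. Regard $s$ as a function of $(\xi,\tau)$ and put
\[
\Gamma_0=1+\zeta_1(\tau)(q_1-1)+\zeta_2(\tau)(q_2-q_1)+\frac{\theta(s)(1+\xi)}{1+\theta(s)\xi}(q_3-q_2).
\]
The last term vanishes for $-1<\xi\le-1+\epsilon$, and we extend it by zero to $\xi\le-1$. Thus $\Gamma_0$ is smooth on $\R^2$. Each term is nonincreasing in $\tau$.

Along the line $s$, the function $\Gamma_0J/(1-\xi^2)$ is even for $s\ge-2$. It equals
\[
(1-\zeta_2)\rho^1+\zeta_2\rho^2\quad\text{for }-3\le s\le-2,\qquad(1-\theta)\rho^2+\theta\rho^3\quad\text{for }s\le-3.
\]
So $\Gamma_0$ satisfies (3), and for $s\le-2$ its profiles lie in the convex hull $\mathcal K$ of $\rho^1,\rho^2,\rho^3$.

\textit{Step 4. (Strict monotonicity)} Let $e(\tau)=\exp(1/\tau)$ for $\tau<0$ and $e(\tau)=0$ otherwise. Let $\chi_\pm(\xi)=\chi_0(\xi)\pm\chi_0(-\xi)$, and put
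\[
\Gamma_1=e(\tau)+\frac{a_1(s)\chi_-(\xi)+a_2(s)\chi_+(\xi)}J.
\]
Since $\chi_+$ is even, the identity in (3) for $\Gamma_1$ determines $a_1$ independently of $a_2$. The function $a_1$ is smooth and vanishes for $s\ge-3$.

Take $K\ge1$ bounding $|J_s/J|$ for $|\xi|\le\frac12$. Take a smooth $a_3\ge|a_1|+|a_1'|$ vanishing for $s\ge-2$, and let $a_2\ge0$ solve $-a_2'=K(a_2+a_3)$ with $a_2(0)=0$. As $|\chi_-|\le\chi_+$,
\[
J\,\partial_s\frac{a_1\chi_-+a_2\chi_+}J\le\chi_+\big(|a_1'|+K|a_1|+a_2'+Ka_2\big)\le0.
\]
So $\Gamma_1\ge0$, and it has negative $\tau$-derivative for $\tau<0$.

For any $\eta>0$ the function $\Gamma=\Gamma_0+\eta\Gamma_1$ satisfies (1)--(3). For $-6\le s\le-2$, the ratio of $\rho_s$ to an element of $\mathcal K$ is $1+O(\eta)$. So (4) follows from \eqref{eq:stable} when $\eta$ and $\epsilon_1$ are small.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:qq}}\label{sec:appendix}

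Replacing $u$ by its support at the intermediate point in question, we may assume $u=b(\cdot,y')+a'$. Put
\[
\mathcal A(x,p)=b_{xx}(x,Y(x,p)),\qquad p=b_x(x_t,y),\qquad\eta=b_x(x_t,y')-p.
\]
Then $\psi'=\eta\cdot\dot x$. Differentiating $b_y(x_t,y)$ twice in $t$ gives $\ddot x^k=-D_{p_k}\mathcal A_{ij}(x_t,p)\dot x^i\dot x^j$. By B2 and Taylor's formula,
\begin{align*}
\psi''&=[\mathcal A(x_t,p+\eta)-\mathcal A(x_t,p)-\eta\cdot D_p\mathcal A(x_t,p)]_{ij}\dot x^i\dot x^j\\
&=\int_0^1(1-s)D_{p_kp_l}\mathcal A_{ij}(x_t,p+s\eta)\,\dot x^i\dot x^j\eta_k\eta_l\,ds.
\end{align*}
Split $\dot x$ into its components parallel and orthogonal to $\eta$. By A3w,
\[
\psi''\ge-C|\eta||\dot x||\eta\cdot\dot x|\ge-\Lambda|\psi'|,
\]
with $\Lambda=\Lambda(b,\X,\Y)$. So if $\psi'(s)>0$, then $\psi'(t)\ge e^{-\Lambda}\psi'(s)$ for all $t\ge s$. This proves the first claim.

For the second, there is nothing to prove if $\psi(1/2)\le\psi(0)$. Otherwise the mean value theorem and the preceding inequality give
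\[
\psi(1)-\psi(1/2)\ge e^{-\Lambda}[\psi(1/2)-\psi(0)].
\]
Hence $\psi(1/2)\le-h/(1+e^\Lambda)$. \qed

\end{document}
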